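\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ivol}{Ivol}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rk}{rank}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}

\begin{document}
\title[Finite groups of birational automorphisms]{On finite groups of birational automorphisms in arbitrary Kodaira dimension}
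\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that a finite group of birational automorphisms of a non-uniruled variety $X$ has order at most $c\cdot\Ivol(X)$, modulo translations of the fibres of the Iitaka fibration. Here $\Ivol(X)$ is the Iitaka volume and $c$ depends only on the dimension. In particular, finite groups acting faithfully on regular Calabi--Yau varieties of fixed dimension have bounded order.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We work over the complex numbers.

\begin{theorem}\label{t_main} For every positive integer $n$ there is a constant $c$ with the following property. If $X$ is a smooth projective variety of dimension $n$ which is not uniruled, then every finite subgroup $G\subset\Bir(X)$ has a normal abelian subgroup $A$ such that
$$
|G/A|\leq c\cdot\Ivol(X).
$$
One may take for $A$ the elements which act trivially on the base of the Iitaka fibration and by translations on its geometric generic fibre $F$. Thus $A$ is generated by $2q(F)$ elements, and $|G|\leq c\cdot \Ivol(X)$ if $q(F)=0$.
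\end{theorem}

Here $q$ denotes the irregularity, and a \emph{translation} is an element of an abelian variety acting birationally. If $\kappa$ is the Kodaira dimension of $X$, then the \emph{Iitaka volume} is
$$
\Ivol(X)=\limsup_{m\to\infty}\frac{\kappa!\,h^0(X,\OO_X(mK_X))}{m^{\kappa}}.
$$

If $X$ is of general type, then $\Bir(X)$ is finite and $F$ is a point. In this case \eqref{t_main} is the inequality $|\Bir(X)|\leq c\cdot\vol(X,K_X)$ of Hacon, M\textsuperscript{c}Kernan and Xu, \cite{HMX13}, which extends the theorems of Hurwitz for curves and of Xiao, \cite{Xiao95}, for surfaces. Our purpose is to remove the hypothesis of general type. The theorem of \cite{HMX13} is used in the proof.

Prokhorov and Shramov, \cite{PS14}, proved that if $X$ is not uniruled then the finite subgroups of $\Bir(X)$ have abelian subgroups of bounded index, and that they have bounded order if $q(X)=0$. Their bounds depend on $X$. The image of $\Bir(X)$ in the automorphism group of the canonical ring is finite by a theorem of Deligne, Nakamura and Ueno, see \cite[14.10]{Ueno75}, but this says nothing about the action on $F$.

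Products of curves show that linear growth in \eqref{t_main} is optimal in every positive Kodaira dimension. The subgroup $A$ cannot be omitted, even if no abelian variety acts on $X$. Indeed, let $X$ be the elliptic modular surface of level $m\geq 5$ and let $\mu=|\mathrm{SL}_2(\ZZ/m)|/2$. The group $G=(\ZZ/m)^2\rtimes \mathrm{SL}_2(\ZZ/m)$ acts on $X$, and
$$
\Ivol(X)=\mu\left(\frac 14-\frac 1m\right),\qquad |G/A|=2\mu,\qquad |A|=m^2.
$$

The heart of \eqref{t_main} is the case $\kappa=0$, when the Iitaka volume is one:

\begin{theorem}\label{t_zero} For every positive integer $n$ there is a constant $c$ such that if $X$ is a smooth projective variety of dimension $n$ and Kodaira dimension zero, then the translations have index at most $c$ in every finite subgroup $G\subset \Bir(X)$. In particular, if $q(X)=0$ then $|G|\leq c$.
\end{theorem}

For K3 surfaces the optimal bound is $3840$, see \cite{Mukai88} and \cite{Kondo99}. As far as we know, \eqref{t_zero} is new already for Calabi--Yau threefolds, which are not known to have finitely many topological types. Applying it to the universal cover, we get:

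\begin{corollary}\label{c_pi} In each dimension, only finitely many finite groups occur as the fundamental group of a smooth projective variety of Kodaira dimension zero.
\end{corollary}

If $X$ is regular then we can bound $A$ as well:

\begin{theorem}\label{t_regular} Fix $n$ and $v>0$. There is a constant $c$ such that if $X$ is a smooth projective non-uniruled variety of dimension $n$, with $q(X)=0$ and $\Ivol(X)\leq v$, then every finite subgroup of $\Bir(X)$ has order at most $c$.
\end{theorem}

There is also a statement with no hypothesis on $X$:

\begin{corollary}\label{c_all} For every $n$ there is a constant $c$ with the following property. Let $X$ be a variety of dimension $n$ and let $Y$ be a smooth projective model of the base of its maximal rationally connected fibration. Then every finite subgroup of $\Bir(X)$ has a normal metabelian subgroup of index at most $c\cdot\Ivol(Y)$.
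\end{corollary}

Our constants are not explicit, and we do not improve the value of the constant for varieties of general type.

\begin{question} Can the constant in \eqref{t_regular} be chosen to be a polynomial in $v$? What is the largest finite group which acts faithfully on a simply connected Calabi--Yau threefold?
\end{question}

As in \cite{HMX13}, the results above come from a statement about quotients. We call a normal projective variety $V$ \emph{$K$-trivial} if it has canonical singularities and $K_V\sim 0$. If a finite abelian group $G$ acts faithfully on a $K$-trivial variety $X$, preserving the volume form, then $V=X/G$ is $K$-trivial and $G$ is a quotient of the first homology group of the smooth locus $V_{\reg}$. The order of a finite group is bounded in terms of the orders of its abelian subgroups, and so the main point is:

\begin{theorem}\label{t_torsion} If $V$ is a $K$-trivial variety of dimension $n$, then the order of the torsion subgroup of $H_1(V_{\reg},\ZZ)$ is bounded in terms of $n$.
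\end{theorem}

\begin{remark} We use three theorems from the recent preprints \cite{LA}, \cite{UPI} and \cite{ULI}. They are stated as \eqref{t_good}, \eqref{t_index} and \eqref{t_denominator}, and they are not used in \S\ref{s_width}--\S\ref{s_monodromy}. For $n\leq 3$, the cases needed for \eqref{t_zero}, \eqref{c_pi} and \eqref{t_torsion} are contained in \cite{KMM94}, \cite{JL21} and \cite{FM00}.
\end{remark}

\subsection{Sketch of the proof of \eqref{t_torsion}}

We use induction on $n$. Suppose first that $V$ has a fibration $V\to Z$ with general fibre $F$. We may arrange that $Z$ either has torsion canonical class or is a Fano variety in a bounded family. Torsion comes from $F$, from $Z$, from the multiple fibres, and from the monodromy of the Albanese variety of $F$. The last source is the only delicate one. The canonical bundle formula bounds the degree of the period map on a suitable curve in $Z$, and this leaves finitely many possibilities for the monodromy.

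Otherwise we reduce to the case when $G=H_1(V_{\reg},\ZZ)$ is finite, and the corresponding cover $X$ is terminal and regular. Pick an ample $\QQ$-divisor $L$ on $V$ of volume about one. On the diagonal quotient
$$
Y=(X\times X)/G
$$
it induces a polarisation $P$ of volume comparable to $|G|$. We estimate in two ways the jets which $P$ separates at a general point.

If $P$ separates many fewer jets than its volume predicts, then $Y$ is fibred by non kawamata log terminal centres of small degree. By \cite{HMX13}, their inverse images in $X\times X$ cannot be of general type. As $\Cl(X\times X)=\Cl(X)\oplus\Cl(X)$, such a fibration factors through one of the projections, and then its fibres have large degree. So if $|G|$ is large, $P$ separates many jets.

On the other hand, as $G$ is abelian, the graph of each $g\in G$ descends to a copy of $V$ in $Y$. This copy has small volume and semistable normal bundle of degree zero, so it is cheap to vanish along it. As the canonical class is trivial, a Wronskian of sections of $mP$ is a section of a multiple of $P$, and it vanishes to high order along all of the graphs simultaneously. This gives a divisor on $V$ which is too singular at a general point.

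The idea of bounding the Seshadri constant of a diagonal quotient is taken from \cite{UPI}. There the quotients $X^t/G$ of the powers of an index one cover are used to bound the index, by means of Frobenius and chains of curves. We use instead a Wronskian and the class group of the product, and we only need $t=2$.

\section{Preliminaries}

\subsection{Notation and Conventions} A quantity is \emph{bounded} if it is bounded in terms of the dimension. Group actions are faithful, unless they are induced on a base or on a module. Homology has integer coefficients. A \emph{contraction} is a projective surjection of normal varieties with connected fibres, and a \emph{birational contraction} is a birational map whose inverse contracts no divisor. The \emph{standard coefficients} are the numbers $1-1/r$, where $r$ is a positive integer. We abbreviate kawamata log terminal to klt.

If $V$ is normal and projective, then $q(V)$ is the irregularity of a resolution. The Iitaka dimension $\kappa(D)$ of a Weil divisor is defined using the sheaves $\OO_V(mD)$. It is unchanged by finite pullback.

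If $X$ is not uniruled, then its translations form an abelian variety of dimension at most $q(X)$, which is a normal subgroup of $\Bir(X)$. If $X$ is a terminal minimal model, this group is $\Aut^0(X)$. See \cite{Hanamura87} and \cite{Hanamura88}. A finite subgroup of $\Bir(X)$ acts regularly on some smooth projective model of $X$.

\subsection{Minimal models and the canonical bundle formula}

\begin{theorem}[{\cite[11.1]{LA}}]\label{t_good} A projective klt pair $(Y,\Delta)$ with rational coefficients, such that $K_Y+\Delta$ is pseudo-effective, has a good minimal model.
\end{theorem}

In view of \cite{BDPP13}, a smooth projective variety which is not uniruled therefore has non-negative Kodaira dimension.

\begin{theorem}[{\cite[1.2]{UPI}}]\label{t_index} There is a positive integer $a=a(n)$ such that if $(Y,\Delta)$ is a projective klt pair of dimension $n$ with standard coefficients and $K_Y+\Delta\sim_{\QQ}0$, then $a(K_Y+\Delta)$ is an integral principal divisor.
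\end{theorem}

Let $(Y,\Delta)$ be a projective klt pair of dimension $n$ with standard coefficients. Let $f\colon Y\to Z$ be a contraction, with $d=\dim Z>0$, such that $K_Y+\Delta\sim_{\QQ}f^*D$. The canonical bundle formula, \cite{FM00} and \cite{Ambro04}, gives
$$
D\sim_{\QQ}K_Z+B+M.
$$
The coefficient of a prime divisor $Q$ in $B$ is one minus the log canonical threshold of $f^*Q$ over the generic point of $Q$. By \cite[1.1]{HMX14} these coefficients belong to a DCC set which depends only on $n$. The divisor $M$ is the pushforward of a nef $\QQ$-divisor $M_W$ on a resolution $W\to Z$, and $(Z,B+M)$ is a generalised klt pair in the sense of \cite{BZ16}. There is also an ordinary klt pair $(Z,\Delta_Z)$ such that $D\sim_{\QQ}K_Z+\Delta_Z$, see \cite[0.2]{Ambro05}.

\begin{theorem}[{\cite[\S 4, \S 7]{ULI}}]\label{t_denominator} There is a positive integer $p=p(n)$ such that we may choose $M_W$ with $pM_W$ Cartier.
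\end{theorem}

In \cite{ULI} the coefficients of $M_W$ are identified, up to integers, with weights of forms over curves. The denominators of these weights are bounded there in terms of the dimension and the index of the generic fibre alone. Thus the vertical coefficients of $\Delta$ play no role, and the index is bounded by \eqref{t_index}. For $\Delta=0$ see also \cite[4.1]{UPI}.

\begin{lemma}\label{l_base} Suppose that $D$ is ample. Then $D^d$ is bounded away from zero. Further, we may choose $W$ with a base point free divisor $H$, which defines a birational morphism, such that $(M_W\cdot H^{d-1})/D^d$ is bounded.
\end{lemma}
\begin{proof} Take $W$ to be a log resolution, and let $B_W$ be the strict transform of $B$ plus the reduced exceptional divisor. Then $D_W=K_W+B_W+M_W$ has volume $D^d$. By \eqref{t_denominator} and \cite[1.3]{BZ16}, there is a bounded integer $m$ such that $|\lfloor mD_W\rfloor|$ is birational. Hence $D^d\geq m^{-d}$.

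Blowing up further, we may assume that the mobile part $H$ is free. As $K_W+(2d+1)H$ is big, \cite[2.3.4]{HMX13}, the divisor
$$
(1+(2d+2)m)D_W-(M_W+H)
$$
is pseudo-effective. Therefore
\[
M_W\cdot H^{d-1}\leq (M_W+H)^d\leq (1+(2d+2)m)^dD^d.\qedhere
\]
\end{proof}

\subsection{$K$-trivial varieties} Let $X$ be $K$-trivial. A \emph{volume form} is a generator of $\OO_X(K_X)$. If a finite group $G$ preserves it, then no non-trivial element fixes a divisor pointwise. So $X\to X/G$ is \'etale in codimension one, and $X/G$ is klt with trivial canonical divisor, that is, $X/G$ is $K$-trivial. Conversely, a finite cover of $X$ which is \'etale in codimension one is $K$-trivial.

\begin{lemma}\label{l_albanese} If $V$ is $K$-trivial, then $V\to\Alb(V)$ is an \'etale locally trivial fibration whose fibre $F$ is $K$-trivial. The group $T=\Aut^0(V)$ is an abelian variety and $T\to\Alb(V)$ is an isogeny. Its kernel $N$ acts faithfully on $F$, preserving the volume form, and $q(F/N)=0$.
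\end{lemma}
\begin{proof} By \cite[8.3]{Kawamata85} the Albanese map has connected fibres and becomes a product after an isogeny. Averaging over the kernel of this isogeny, we see that vector fields on $\Alb(V)$ lift to $V$. So $T\to \Alb(V)$ is surjective. As $V$ is not uniruled, $T$ is an abelian variety, and $N$ is finite by the theorem of Nishi and Matsumura. Thus $V=(T\times F)/N$. The remaining assertions follow, since $q(V)=\dim T+q(F/N)$.
\end{proof}

The same argument shows that $\Aut^0(V)\to \Alb(V)$ is an isogeny whenever $V$ is canonical and $K_V\sim_{\QQ}0$.

\subsection{Torsion} If $E$ is a finitely generated abelian group, we write $t(E)$ for the order of its torsion subgroup. If $\Gamma$ acts on $E$, we write $E_\Gamma$ for the coinvariants.

\begin{lemma}\label{l_torsion} Let $E$, $E'$ and $E''$ be finitely generated abelian groups.
\begin{enumerate}
\item If $E'\to E\to E''\to 0$ is exact and $\rk E=\rk E'+\rk E''$, then $t(E)\leq t(E')t(E'')$.
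\item If $\Gamma$ acts on $E$ and $\Lambda$ is $E$ modulo torsion, then $t(E_\Gamma)\leq t(E)t(\Lambda_\Gamma)$.
\item If in addition $\Gamma$ is finite, then $t(\Lambda_\Gamma)\leq|\Gamma|^{\rk\Lambda}$.
\item If a finite group $\Gamma$ acts by group automorphisms on an abelian variety $T$, then $T^\Gamma$ has at most $|\Gamma|^{2\dim T}$ components.
\end{enumerate}
\end{lemma}
\begin{proof} In (1) the kernel of $E'\to E$ is finite, so the torsion of $E'$ surjects onto the torsion of its image. This gives (1), and (2) is a special case. The norm $\Lambda_\Gamma\to\Lambda$ kills torsion, and its composite with the projection to $\Lambda_\Gamma$ is multiplication by $|\Gamma|$. This gives (3). Finally $T^\Gamma$ is Pontryagin dual to $H^1(T,\ZZ)_\Gamma$, so (4) follows from (3).
\end{proof}

For a normal projective variety $V$ we put
$$
\tau(V)=t(H_1(V_{\reg})).
$$
The exceptional divisors of a resolution $\tilde V$ are independent in $H^2(\tilde V,\QQ)$, by the negativity lemma. By the Gysin sequence, the surjection $H_1(V_{\reg})\to H_1(\tilde V)$ has finite kernel. In particular $H_1(V_{\reg})$ has rank $2q(V)$, and modulo torsion it is $H_1(\Alb(\tilde V))$.

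If $V\dashrightarrow V'$ is a birational contraction, then an open subset of $V'_{\reg}$ whose complement has codimension at least two is an open subset of $V_{\reg}$. So $H_1(V'_{\reg})$ surjects onto $H_1(V_{\reg})$. As the ranks agree,
\[
\tau(V)\leq\tau(V').\tag{$*$}\label{e_contract}
\]

\subsection{The width} Let $P$ be an ample $\QQ$-divisor on a normal projective variety $Y$ of dimension $N$. Following \cite{AI20}, the \emph{width} of $P$ is
$$
w(P)=\sup\{\,\mult_xD\,|\,0\leq D\sim_{\QQ}P\,\},
$$
where $x$ is a very general point. The next two lemmas are weak forms of results in \cite{AI20}.

\begin{lemma}\label{l_jets} If $\theta$ is a rational number such that
$$
0<\theta<\frac{P^N}{N\cdot N!\cdot w(P)^{N-1}},
$$
then $mP$ separates $\theta m$-jets at a general point, for all sufficiently large and divisible $m$.
\end{lemma}
\begin{proof} Choose \'etale coordinates $z_1,\dots,z_N$ and a trivialisation of $mP$ on an open set. Expand sections at $x$ in powers of $z-z(x)$. Order the exponents by degree and then lexicographically, and call the smallest exponent of a section its leading exponent. For general $x$, the set $\Sigma$ of leading exponents does not depend on $x$, and it has $h^0(mP)$ elements.

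If $\alpha\in\Sigma$, there is a section $\sigma_x$ with leading term $(z-z(x))^\alpha$, which depends regularly on the general point $x$. If $\alpha_i>0$, then the derivative of $\sigma_x$ with respect to the $i$th coordinate of $x$ has leading exponent $\alpha-e_i$. So $\Sigma$ is closed under decreasing coordinates.

Put $k=\theta m$. Every element of $\Sigma$ has degree at most $w(P)m$, so at most $Nk(w(P)m+1)^{N-1}$ of them have a coordinate less than $k$. For large $m$ this is less than $h^0(mP)$. Hence some element has all its coordinates at least $k$, and $\Sigma$ contains every exponent of degree at most $k$.
\end{proof}

\begin{lemma}\label{l_fibre} If $W$ is a component of a general fibre of a rational map $Y\dashrightarrow S$, and $W$ has codimension $b>0$, then
$$
P^N\leq \binom Nb\, w(P)^b\,(P^{N-b}\cdot W).
$$
\end{lemma}
\begin{proof} We may assume that the fibre is very general. On a resolution of the map, the strict transform of $W$ is smooth with trivial normal bundle. No non-zero section of $mP$ vanishes along it to order greater than $k=\lfloor w(P)m\rfloor$. Filtering by the order of vanishing, we get $h^0(mP)\leq\binom{k+b}b h^0(mP|_W)$ on this resolution. Now let $m$ go to infinity.
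\end{proof}

\section{Fibrations from large width}\label{s_width}

In this section we show that large width forces a fibration whose fibres are not of general type. The construction of the fibration follows \cite{EKL95}, \cite{HK03} and \cite{Nakamaye05}.

\begin{proposition}\label{p_gap} For every $N$ there is a constant $\gamma>1$ with the following property. Let $U$ be a $K$-trivial variety of dimension $N$, let $G$ be a finite group acting on $U$ and preserving the volume form, and let $P$ be an ample $\QQ$-divisor on $Y=U/G$. Let $s>0$ be a rational number such that
$$
s^N\geq\gamma P^N\qquad\text{and}\qquad w(P)>2^Ns.
$$
Then there is a dominant rational map $Y\dashrightarrow S$ whose general fibre $W$ is irreducible, of dimension $0<e<N$, such that
\begin{enumerate}
\item $s^{N-e}(P^e\cdot W)\leq P^N$, and
\item the components of the inverse image of $W$ in $U$ are not of general type.
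\end{enumerate}
\end{proposition}
\begin{proof} Fix $m$ such that $mP$ is very ample, $ms$ is an integer, and some non-zero section of $mP$ vanishes to order at least $2^Nms$ at a general point. For a smooth point $x$, let $\Sigma_k(x)$ be the space of sections of $mP$ which vanish to order at least $k$ at $x$, and let $B_k(x)$ be its base locus. Over a dense open set the spaces $\Sigma_k(x)$ form vector bundles, and the local dimensions $\dim_xB_k(x)$ are constant.

For the $N+1$ values $k=2^ims$, $0\leq i\leq N$, these dimensions are non-decreasing and lie between $0$ and $N-1$. So there is an integer $k\geq ms$ such that
$$
e=\dim_xB_k(x)=\dim_xB_{2k}(x)<N.
$$
Let $W_x$ be a component of $B_k(x)$ of dimension $e$ through $x$. It is also a component of $B_{2k}(x)$. After an \'etale base change in the variable $x$, the $W_x$ are the fibres of an irreducible family $\mathcal{W}=\{(x,y)\,|\,y\in W_x\}$. As $x\in W_x$, the second projection of $\mathcal W$ is dominant.

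Let $\sigma(x,y)$ be a local section of the bundle $\Sigma_{2k}$. Its derivatives with respect to $x$, of order at most $k$, are sections of $\Sigma_k$, and so they vanish on $\mathcal W$. At a general point of $\mathcal W$ the second projection is smooth, so the $x$-directions span the normal space of $\mathcal W$. It follows that $\sigma$ vanishes to order at least $k$ along $\mathcal W$. Thus every element of $\Sigma_{2k}(x)$ vanishes to order at least $k$ along $W_x$.

Let $(x,y)$ be a general point of $\mathcal W$. We have just seen that $\Sigma_{2k}(x)\subset\Sigma_k(y)$. So $B_k(y)\subset B_{2k}(x)$, and the right hand side coincides with $W_x$ near $y$. As $y$ is a general point of $Y$, we have $\dim_yB_k(y)=e$. Hence $W_x$ is the only component of $B_k(y)$ through $y$. It follows that $x\mapsto[W_x]$ is a well defined rational map from $Y$ to the Chow variety, with general fibre $W=W_x$.

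The intersection of $N-e$ general members of $\Sigma_{2k}(x)$ has $W$ as a component, with multiplicity at least $k^{N-e}$. The refined B\'ezout theorem, \cite[12.3]{Fulton98}, gives
$$
k^{N-e}\,((mP)^e\cdot W)\leq (mP)^N.
$$
This implies (1). As $s^N>P^N$, it also implies that $e>0$.

Let $\lambda\leq N/k$ be the log canonical threshold of the base ideal of $\Sigma_{2k}(x)$ at the generic point of $W$. Let $\Theta\sim_{\QQ}\lambda mP$ be $\lambda$ times the average of many general members. Near the generic point of $W$, the pair $(Y,\Theta)$ is log canonical and $W$ is its only non-klt centre. The quotient map $\pi\colon U\to Y$ is \'etale there, so the same holds for $(U,\pi^*\Theta)$ and a component $W'$ of $\pi^{-1}(W)$.

Let $W''$ be a resolution of $W'$, and let $G'$ be the stabiliser of $W'$. Since $W'$ contains a general point of $U$, the group $G'$ acts faithfully on it. Tie breaking and Kawamata's subadjunction, in the form \cite[4.2]{HMX14}, give the first inequality in
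$$
\vol(W'',K_{W''})\leq (K_U+\pi^*\Theta)^e\cdot W'\leq\left(\frac Ns\right)^e|G'|\,(P^e\cdot W)\leq\frac{N^N}{\gamma}|G'|.
$$
If $W'$ is of general type, then $|G'|\leq c_e\vol(W'',K_{W''})$, where $c_e$ is the constant of \cite[1.1]{HMX13}. So (2) holds if $\gamma>N^Nc_e$ for all $0<e<N$.
\end{proof}

\begin{lemma}\label{l_notbig} Let $U$ be a terminal $K$-trivial variety and let $g\colon U\dashrightarrow S$ be a dominant map to a projective variety, with $0<\dim S<\dim U$. Suppose that the components of the general fibre are not of general type. If $D$ is the strict transform of a general very ample divisor $H$ on $S$, then $0<\kappa(D)<\dim U$.
\end{lemma}
\begin{proof} Clearly $\kappa(D)>0$. Let $\tilde U\to U$ be a resolution on which $g$ is a morphism. As $U$ is terminal, $K_{\tilde U}\sim E\geq 0$, where every exceptional divisor occurs in $E$. Since $D$ is bounded above by a Cartier divisor, there is an integer $l$ such that
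$$
H^0(U,\OO_U(mD))\subset H^0(\tilde U,\OO_{\tilde U}(m(g^*H+lE)))
$$
for all $m$. The restriction of $g^*H+lE$ to a component $W$ of a very general fibre is $lK_W$, which is not big. Hence $D$ is not big.
\end{proof}

\section{The diagonal quotient}\label{s_diagonal}

This section treats the case when there is no invariant fibration:

\begin{theorem}\label{t_primitive} Let $X$ be a terminal $K$-trivial variety of dimension $n$, and let $G$ be a finite abelian group acting on $X$ and preserving the volume form. Suppose that $q(X/G)=0$, and that every $G$-invariant effective Weil divisor on $X$ has Iitaka dimension $0$ or $n$.

Then $|G|$ is bounded.
\end{theorem}

Let $\pi\colon X\to V=X/G$ be the quotient map. Pick an ample $\QQ$-divisor $L$ on $V$ such that $1\leq L^n\leq 2$. Let $Y=(X\times X)/G$ be the quotient by the diagonal action. Let $P$ be the pullback of $p_1^*L+p_2^*L$ under the finite map $Y\to V\times V$, so that
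$$
P^{2n}=\binom{2n}n(L^n)^2\,|G|.
$$

The following count is also used in \cite[\S 4]{SLC}.

\begin{lemma}\label{l_count} There is a very ample multiple $H$ of $L$ such that, for all $j\geq 0$ and $l\geq 0$,
$$
h^0(V_{\reg},\Sym^j\Omega^1_{V}\otimes\OO_V(lH))\leq\binom{j+n-1}{n-1}\binom{l+n}nH^n.
$$
\end{lemma}
\begin{proof} The reflexive cotangent sheaf of $V$ is semistable of degree zero, \cite[5.4]{GKP16}. Let $V_{\reg}=V_n\supset\dots\supset V_0$ be cut out by general members of $|H|$. The curve $V_1$ is complete. If $H$ is a large multiple of $L$, then $\Omega^1_V|_{V_1}$ is semistable by Flenner's restriction theorem, and so is the restriction of $\mathcal E=\Sym^j\Omega^1_V$.

Thus $\mathcal E(-lH)$ has no sections on $V_1$ for $l>0$. By induction the same holds on $V_i$ for $i\geq 2$, as a section would vanish to infinite order along $V_{i-1}$. The restriction sequences now give
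$$
h^0(V_i,\mathcal E(lH))\leq\sum_{l'=0}^lh^0(V_{i-1},\mathcal E(l'H)).
$$
The result follows, since $V_0$ consists of $H^n$ points.
\end{proof}

The main step is:

\begin{lemma}\label{l_wronskian} Let $\theta>64$ be a rational number. If $mP$ separates $\theta m$-jets at a general point of $Y$, for all sufficiently large and divisible $m$, then $\theta\leq 2w(L)$.
\end{lemma}
\begin{proof} Let $X^\circ=\pi^{-1}(V_{\reg})$. By purity $X^\circ\to V_{\reg}$ is \'etale. Let $\mathcal P$ be the pullback of $\OO_Y(mP)$ to $X^\circ\times X^\circ$, so that sections of $mP$ are invariant sections of $\mathcal P$. Put
$$
k=\theta m\qquad\text{and}\qquad\rho=\binom{k+2n}{2n}.
$$
The bundle $J^k\mathcal P$ of $k$-jets has rank $\rho$. It is filtered by the bundles $\Sym^j\Omega^1\otimes\mathcal P$, $j\leq k$. As the canonical bundle is trivial, $\det J^k\mathcal P\simeq\mathcal P^{\otimes\rho}$.

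By assumption there is a space $\Sigma$ of invariant sections, of dimension $\rho$, whose $k$-jets span $J^k\mathcal P$ at a general point. If $\sigma_1,\dots,\sigma_\rho$ is a basis, then
$$
j^k\sigma_1\wedge\dots\wedge j^k\sigma_\rho
$$
is a non-zero section of $\mathcal P^{\otimes\rho}$. Its divisor $R$ does not depend on the basis.

Given $g\in G$, let $\Gamma_g=\{(gy,y)\,|\,y\in X^\circ\}$. Because $G$ is abelian, $\Gamma_g$ is invariant under the diagonal action, with quotient $V_{\reg}$. Its conormal bundle descends to $\Omega^1_V$, and the restriction of $\mathcal P$ descends to $\OO_V(2mL)$. So an invariant section which vanishes to order $j$ along $\Gamma_g$ has its leading term in $H^0(V_{\reg},\Sym^j\Omega^1_V\otimes\OO_V(2mL))$. By \eqref{l_count}, vanishing to order $2k$ along $\Gamma_g$ imposes at most
$$
(1+o(1))\frac{(2k)^n(2m)^nL^n}{(n!)^2}=(1+o(1))\binom{2n}n\frac{4^nL^n}{\theta^n}\,\rho
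$$
conditions on $\Sigma$, as $m\to\infty$. Since $\theta>64$, this is less than $\rho/2$ for large $m$.

So for each $g$ there is a basis of $\Sigma$, at least half of whose members vanish to order at least $2k$ along $\Gamma_g$. Their $k$-jets vanish to order at least $k$. Hence
$$
\mult_{\Gamma_g}R\geq \frac{k\rho}2\qquad\text{for every }g\in G.
$$

Restrict $R$ to $X^\circ\times\{y\}$, for a very general point $y$, and take the closure. We get an effective divisor $R_y\sim\rho m\,\pi^*L$ on $X$, of multiplicity at least $k\rho/2$ at every point of the orbit of $y$. Then $\pi_*R_y\sim|G|\rho mL$ has multiplicity at least $|G|k\rho/2$ at $\pi(y)$. Therefore $w(L)\geq \theta/2$.
\end{proof}

\begin{proof}[Proof of \eqref{t_primitive}] Suppose first that $q(X)>0$. The pullback of an invariant ample divisor on $\Alb(X)$ has Iitaka dimension $q(X)$. So $q(X)=n$ and $X$ is an abelian variety, by \eqref{l_albanese}. The group $\Gamma$ of linear parts of $G$ is a finite subgroup of $\mathrm{GL}_{2n}(\ZZ)$, so its order is bounded. As $G$ is abelian, its translations belong to $X^\Gamma$. This group is finite, since $q(V)=0$, and its order is bounded by (4) of \eqref{l_torsion}.

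So we may assume that $q(X)=0$. If $w(L)$ is large, then \eqref{p_gap}, applied to $U=X$, and \eqref{l_notbig} give an invariant divisor $D$ on $X$ with $0<\kappa(D)<n$. This is excluded, so $w(L)$ is bounded.

Let $N=2n$ and let $\gamma$ be the constant of \eqref{p_gap}. Pick a rational number $s>0$ such that
$$
\gamma P^N\leq s^N\leq 2\gamma P^N.
$$
It suffices to bound $s$. If $w(P)\leq 2^Ns$, then \eqref{l_jets} applies to every
$$
\theta<\frac{s}{2\gamma\, N\cdot N!\cdot 2^{N(N-1)}},
$$
and $s$ is bounded by \eqref{l_wronskian}.

Otherwise we may apply \eqref{p_gap} to the terminal variety $U=X\times X$. We get a map $Y\dashrightarrow S$, with general fibre $W$ of dimension $e$. Let $D$ be the divisor on $U$ given by \eqref{l_notbig}. It is invariant and it is not big. As $q(X)=0$, we have $\Cl(U)=\Cl(X)\oplus\Cl(X)$. So $D\sim p_1^*D_1+p_2^*D_2$, where the classes of $D_1$ and $D_2$ are invariant, and
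$$
H^0(U,\OO_U(mD))=H^0(X,\OO_X(mD_1))\otimes H^0(X,\OO_X(mD_2)).
$$
We may take $D_i\geq 0$. Since $|G|D_i\sim\sum_gg^*D_i$, the Iitaka dimension of $D_i$ is $0$ or $n$. As $D$ is not big, we may assume that $\kappa(D_2)=0$. But then $U\dashrightarrow S$ factors through the first projection, and so through a map $V\dashrightarrow S$.

Thus a component of the inverse image of $W$ has the form $W_1\times X$. The image $\overline W\subset V$ of $W_1$ is a general fibre of $V\dashrightarrow S$, of codimension $b=N-e>0$. The maps $W_1\times X\to W$ and $W_1\to\overline W$ have the same degree, namely the order of the stabiliser of $W_1$. Therefore
$$
P^e\cdot W\geq (\pi^*L)^n\,(L^{n-b}\cdot\overline W)\geq\frac{|G|}{2^nw(L)^b},
$$
by \eqref{l_fibre}. On the other hand, (1) of \eqref{p_gap} gives
$$
s^b(P^e\cdot W)\leq P^N\leq 4^{n+1}|G|.
$$
Hence $(s/w(L))^b\leq 4\cdot 8^n$, and again $s$ is bounded.
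\end{proof}

\section{Monodromy of Albanese varieties}\label{s_monodromy}

Consider a smooth projective family over an open subset of a smooth projective curve. After a finite base change the local monodromies are unipotent, and the Hodge bundles have canonical extensions. By the \emph{degree} of a Hodge bundle we mean the degree of this extension divided by the degree of the base change. The \emph{height} of a family of abelian varieties is the degree of $\mathcal H^{1,0}$. It is invariant under isogeny.

The next result is a variant of the boundedness argument of \cite{Faltings83}.

\begin{proposition}\label{p_monodromy} Fix $g$ and $h$. There is a constant $c$ with the following property. Consider a family of abelian varieties of dimension $g$ and height at most $h$ over a smooth curve. If $\Lambda$ is the first homology group of a fibre and $\Gamma$ is the monodromy group, then $t(\Lambda_\Gamma)\leq c$ and $t((\Lambda^*)_\Gamma)\leq c$.
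\end{proposition}
\begin{proof} Replace the family $\mathcal A$ by $(\mathcal A\times\mathcal A^\vee)^4$. This multiplies $g$ and $h$ by eight, and the new lattice has both $\Lambda$ and $\Lambda^*$ as direct summands. By Zarhin's trick, \cite{Zarhin85}, we may therefore assume that the family is principally polarised, and it suffices to bound $t(\Lambda_\Gamma)$.

Let $\Gamma'\subset\Gamma$ be the kernel of the action on $\Lambda/3\Lambda$. Its index is bounded in terms of $g$. By (2) and (3) of \eqref{l_torsion}, applied to the action of $\Gamma/\Gamma'$ on $\Lambda_{\Gamma'}$, it suffices to bound $t(\Lambda_{\Gamma'})$. So, passing to a cover and increasing $h$, we may assume that the family has a level three structure.

It is then induced by a map $\phi$ to the fine moduli space $\mathcal A_{g,3}$. If $\phi$ is constant then $\Gamma$ is trivial. Otherwise recall that $\det\mathcal H^{1,0}$ extends to an ample line bundle on the Satake compactification, and that the height is the degree of the pullback of this line bundle to the completed curve, \cite[Ch.~V]{FC90}. So the image of $\phi$ belongs to a family of curves of finite type, which depends only on $g$ and $h$, and $\phi$ has degree at most $h$ onto its image.

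By generic topological triviality, \cite{Verdier76}, the monodromy groups of the universal family over the smooth loci of these curves form finitely many conjugacy classes in $\mathrm{Sp}_{2g}(\ZZ)$. They are finitely generated, and $\Gamma$ has index at most $h$ in one of them. So there are finitely many possibilities for $\Gamma$, up to conjugacy.
\end{proof}

\begin{lemma}\label{l_height} Let $f\colon Y\to Z$ be a contraction of projective varieties, where $Y$ is canonical and $K_Y\sim_{\QQ}f^*(K_Z+B+M)$. Let $C\subset W$ be a smooth curve through a general point, where $W$ is a model on which the moduli part $M_W$ is defined as in \S 2.

Then the Albanese varieties of the fibres over $C$ form a family of height at most $M_W\cdot C$.
\end{lemma}
\begin{proof} Let $F$ be a general fibre, let $r=\dim F$ and let $q=q(F)$. Let $F'\to F$ be the index one cover, so that $F'$ is $K$-trivial. Over an open subset of $C$, resolutions of these covers form a smooth family. Denote its Hodge bundles by $\mathcal H^{i,0}$. The Hodge theoretic description of the moduli part, \cite[\S 2--3]{FM00} and \cite[\S 5]{Ambro04}, says that the line bundle $\mathcal H^{r,0}$ has degree $M_W\cdot C$.

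Let $\lambda$ be the determinant of the bundle with fibres $H^{1,0}(\Alb(F))$. After a base change which makes the local monodromies unipotent, cup product gives a map of canonical extensions
$$
\lambda\otimes\mathcal H^{r-q,0}\longrightarrow\mathcal H^{r,0}.
$$
We check that it is not zero. As $F'\to\Alb(F)$ is surjective, a generator of $H^q(\Alb(F),\OO)$ pulls back to a non-zero class in $H^q(F',\OO_{F'})$. As $F'$ has rational singularities and $K_{F'}\sim 0$, Serre duality shows that this class has non-zero product with some element of $H^{r-q}(F',\OO_{F'})$. Now take complex conjugates on a resolution.

The canonical extension of $\mathcal H^{r-q,0}$ is nef, by the semipositivity theorem, \cite[\S 4]{Kawamata81}. It has a non-zero map to the line bundle $\mathcal H^{r,0}\otimes\lambda^{-1}$, which therefore has non-negative degree.
\end{proof}

\section{Torsion in fibrations}\label{s_fibrations}

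\begin{theorem}\label{t_fibred} Assume \eqref{t_torsion} in dimension less than $n$.

If $V$ is a $K$-trivial variety of dimension $n$ which has an effective Weil divisor $D$ with $0<\kappa(D)<n$, then $\tau(V)$ is bounded.
\end{theorem}

We first choose a convenient fibration.

\begin{lemma}\label{l_choice} There is a birational contraction $V\dashrightarrow V'$ to a $K$-trivial variety and a contraction $f\colon V'\to Z$, with $0<\dim Z<n$, such that either
\begin{enumerate}
\item $Z$ is klt and $K_Z\sim_{\QQ}0$, or
\item $Z$ is a $\QQ$-factorial klt Fano variety.
\end{enumerate}
\end{lemma}
\begin{proof} Take a small $\QQ$-factorialisation of $V$, \cite{BCHM10}, and apply \eqref{t_good} to $(V,\epsilon D)$ for a small rational $\epsilon>0$. We get a birational contraction to a $\QQ$-factorial $K$-trivial variety $V'$ and a contraction $f\colon V'\to Z$ with $0<\dim Z<n$. Among all such pairs $(V',f)$, choose one with $\dim Z$ minimal.

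There is a klt pair $(Z,\Delta_Z)$ with $K_Z+\Delta_Z\sim_{\QQ}0$. Let $Z'\to Z$ be a small $\QQ$-factorialisation. If $K_{Z'}$ is pseudo-effective, then $\Delta_Z=0$ and (1) holds. Otherwise \cite{BCHM10} gives a birational contraction $Z\dashrightarrow Z_1$ and a Mori fibre space $Z_1\to Z_2$.

Let $Z_1\to S$ be any contraction with $\dim S>0$. Let $H$ be a general very ample divisor on $S$, and let $D'$ be its strict transform on $V'$. A rational function with poles bounded by $mD'$ is constant on the general fibre of $f$, and so it comes from $Z_1$. Every prime divisor of $Z_1$ is dominated by a prime divisor of $V'$, and so this function belongs to $H^0(S,\OO_S(mH))$. Conversely, a product of $m$ sections of $H$ has poles bounded by $mD'$. Hence $S$ is the ample model of $D'$, and a good minimal model of $(V',\epsilon D')$ is a $K$-trivial variety with a contraction to $S$.

By minimality, $Z_2$ is a point. So $Z_1$ is Fano, and taking $S=Z_1$ we get (2).
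\end{proof}

\begin{proof}[Proof of \eqref{t_fibred}] By \eqref{e_contract} we may replace $V$ by the variety $V'$ of \eqref{l_choice}. The general fibre $F$ of $f\colon V\to Z$ is $K$-trivial. Let $Z^\circ\subset Z_{\reg}$ be a dense open set over which $V_{\reg}$ is a topological fibre bundle with fibre $F_{\reg}$, and let $\Gamma=\pi_1(Z^\circ)$. For each prime divisor $Q\subset Z\setminus Z^\circ$, choose a prime divisor of $V$ which dominates $Q$, and let $m_Q$ be its multiplicity in the pullback of $Q$.

We claim that
\[
\tau(V)\leq\tau(F)\cdot t(\Lambda_\Gamma)\cdot\tau(Z)\cdot\prod_Qm_Q,\tag{$\dagger$}\label{e_product}
\]
where $\Lambda=H_1(\Alb(F))$. Define $E$ by the exact sequence
$$
H_1(F_{\reg})_\Gamma\longrightarrow H_1(V_{\reg})\longrightarrow E\longrightarrow 0.
$$
By the global invariant cycle theorem, \cite[4.1.1]{Deligne71}, applied on a resolution, the first map is injective after tensoring with $\QQ$. A holomorphic one form on a resolution which vanishes on the general fibre comes from the base, so $E$ has rank $2q(Z)$. By \eqref{l_torsion},
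$$
\tau(V)\leq\tau(F)\,t(\Lambda_\Gamma)\,t(E).
$$
The homotopy sequence of the bundle over $Z^\circ$ shows that $E$ is a quotient of $H_1(Z^\circ)$. Let $\gamma_Q$ be the class of a small loop around $Q$. A small disc transverse to the chosen divisor over $Q$ shows that $m_Q\gamma_Q=0$ in $E$. So the $\gamma_Q$ generate a subgroup of $E$ of order at most $\prod m_Q$. The quotient of $E$ by this subgroup is a quotient of $H_1(Z_{\reg})$ of the same rank. This proves \eqref{e_product}.

The factor $\tau(F)$ is bounded by induction. Write $K_Z+B+M\sim_{\QQ}0$, using the canonical bundle formula. The coefficient of $Q$ in $B$ is at least $1-1/m_Q$. Let $C\subset Z$ be a general complete intersection curve for a very ample divisor $H$. Then $B\cdot C\geq 0$, $M\cdot C\geq 0$, and
$$
B\cdot C+M\cdot C=-K_Z\cdot C.
$$
By the Lefschetz theorem, $\pi_1(C\cap Z^\circ)$ surjects onto $\Gamma$. As $q(F)\leq n$, \eqref{l_height} and \eqref{p_monodromy} show that $t(\Lambda_\Gamma)$ is bounded provided that $M\cdot C$ is bounded.

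Suppose that $K_Z\sim_{\QQ}0$. Then $B=0$ and $M\cdot C=0$. In particular every $m_Q$ is one. The index one cover $\tilde Z\to Z$ is $K$-trivial, and its Galois group $\mu$ has bounded order by \eqref{t_index}. There is an exact sequence
$$
H_1(\tilde Z_{\reg})_\mu\longrightarrow H_1(Z_{\reg})\longrightarrow\mu\longrightarrow 0,
$$
whose first two terms have the same rank. So $\tau(Z)$ is bounded, by induction and \eqref{l_torsion}.

Now suppose that $Z$ is Fano. The generalised pair $(Z,B+M)$ is klt and numerically trivial, the coefficients of $B$ belong to a fixed DCC set, and $pM_W$ is Cartier by \eqref{t_denominator}. By \cite[2.48]{Birkar19} it is generalised $\epsilon$-log canonical, where $\epsilon>0$ depends only on $n$. Hence $m_Q\leq 1/\epsilon$ and $Z$ is $\epsilon$-log canonical. By \cite[1.1]{Birkar21}, the $\epsilon$-log canonical Fano varieties of fixed dimension form a bounded family. So we may choose $H$ such that $-K_Z\cdot C$ is bounded. Then $M\cdot C$ is bounded, and so is the number of $Q$ with $m_Q>1$.

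Finally $q(Z)=0$, so $H_1(Z_{\reg})$ is finite. The corresponding cover of $Z$ is again an $\epsilon$-log canonical Fano variety, and its anticanonical volume is $\tau(Z)$ times that of $Z$. As both varieties belong to a bounded family, $\tau(Z)$ is bounded.

In both cases every factor on the right of \eqref{e_product} is bounded.
\end{proof}

\section{Proof of \eqref{t_torsion}, \eqref{t_zero} and \eqref{t_main}}

\begin{proof}[Proof of \eqref{t_torsion}] We use induction on $n$, starting with a point. If $q(V)=n$ then $V$ is an abelian variety and $\tau(V)=1$. If $0<q(V)<n$, we apply \eqref{t_fibred} to the pullback of an ample divisor on $\Alb(V)$.

So we may assume that $G=H_1(V_{\reg})$ is finite. The corresponding cover of $V$ is $K$-trivial. Let $X$ be a $G$-equivariant terminalisation of this cover, obtained by running the relative equivariant minimal model program on an equivariant resolution, \cite{BCHM10}. Then $G$ preserves the volume form of $X$. So $V_1=X/G$ is $K$-trivial, $q(V_1)=0$ and $|G|\leq\tau(V_1)$.

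If $X$ has an invariant effective divisor of Iitaka dimension strictly between $0$ and $n$, then so does $V_1$, and $\tau(V_1)$ is bounded by \eqref{t_fibred}. Otherwise $|G|$ is bounded by \eqref{t_primitive}.
\end{proof}

\begin{lemma}\label{l_symplectic} If a finite group $G$ acts on a $K$-trivial variety $X$, preserving the volume form, then $G\cap\Aut^0(X)$ has bounded index in $G$.
\end{lemma}
\begin{proof} Let $T=\Aut^0(X)$ and $A=G\cap T$. The variety $X/A$ is $K$-trivial and has the same irregularity as $X$, so $\Aut^0(X/A)=T/A$ by \eqref{l_albanese}. Replacing $X$ by $X/A$ and $G$ by $G/A$, we may assume that $G\cap T$ is trivial, and we have to bound $|G|$.

If the abelian subgroups of a finite group have order at most $b$, then its order is bounded in terms of $b$. Indeed, every prime which divides the order is at most $b$. A maximal normal abelian subgroup of a Sylow subgroup is its own centraliser, so every Sylow subgroup has order at most $b\cdot b!$.

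We may therefore assume that $G$ is abelian. As $q(X)\leq\dim X$, passing to a subgroup of bounded index, we may assume that $G$ acts trivially on $H^1(X,\ZZ)$. Then $G$ commutes with $T$. So $T$ acts faithfully on $V=X/G$, and $T=\Aut^0(V)$.

The orbit map $T\to V_{\reg}$ of a general point lifts to $X$. So the surjection $H_1(V_{\reg})\to G$ kills the image of $H_1(T)$. If $N$ is the kernel of the isogeny $T\to\Alb(V)$, it follows that
$$
|G|\leq\tau(V)\,|N|.
$$
If $F$ is a fibre of the Albanese map of $V$, then \eqref{l_albanese} shows that $F/N$ is $K$-trivial and $|N|\leq\tau(F/N)$. Now apply \eqref{t_torsion} to $V$ and to $F/N$.
\end{proof}

\begin{proof}[Proof of \eqref{t_zero}] We may assume that $G$ acts regularly on $X$. Then $K_X$ is the pullback of $K_{X/G}+\Delta$, where $(X/G,\Delta)$ is klt with standard coefficients. By \eqref{t_good} this pair has a minimal model $(V,\Delta_V)$ with $K_V+\Delta_V\sim_{\QQ}0$. By \eqref{t_index}, $a(K_V+\Delta_V)\sim 0$ for a bounded integer $a$.

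Let $X'$ be the normalisation of $V$ in the function field of $X$. Its canonical divisor is the pullback of $K_V+\Delta_V$, so its index one cover $\tilde X$ is $K$-trivial. Let $\mu$ be the Galois group of $\tilde X\to X'$, and let $\tilde G$ be the group of all lifts to $\tilde X$ of elements of $G$. The character $\chi$ by which $\tilde G$ acts on the volume form satisfies $\chi^a=1$, and it is injective on $\mu$. So $|\mu|\leq a$. Further, $G_0=\ker\chi$ commutes with $\mu$ and maps isomorphically onto a subgroup of $G$ of index at most $a$.

Let $T=\Aut^0(\tilde X)$. By \eqref{l_symplectic}, $G_0\cap T$ has bounded index in $G_0$. It is contained in $T^\mu$, which has a bounded number of components by (4) of \eqref{l_torsion}. The identity component of $T^\mu$ is an abelian variety which acts on $X'$. So the elements of $G_0$ which belong to it are translations of $X$.
\end{proof}

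\begin{proof}[Proof of \eqref{t_main}] We may assume that $G$ acts regularly and, by \eqref{t_zero}, that $\kappa>0$. Let $R$ be the canonical ring of $X$ and let $Z=\Proj R$. Let $\overline G$ be the image of $G$ in $\Aut(Z)$ and let $K$ be the kernel.

Define $\Delta$ on $X/G$ as in the previous proof. In sufficiently divisible degrees, the log canonical ring of $(X/G,\Delta)$ is $R^G$. So a good minimal model of this pair has a contraction to $Z/\overline G$, and its log canonical divisor is the pullback of an ample $\QQ$-divisor $D$. The pullback of $D$ to $Z$ is the polarisation given by $R$. Hence
$$
\Ivol(X)=|\overline G|\cdot D^\kappa,
$$
and \eqref{l_base} shows that $|\overline G|/\Ivol(X)$ is bounded.

The group $K$ acts faithfully and birationally on $F$, which has Kodaira dimension zero. The algebraic closure of $\CC(Z)$ is isomorphic to $\CC$, so \eqref{t_zero} shows that $A$ has bounded index in $K$. Conjugation by an element of $G$ takes translations of $F$ to translations, so $A$ is normal in $G$. Finally, $A$ is a finite subgroup of an abelian variety of dimension at most $q(F)$.
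\end{proof}

\begin{proof}[Proof of \eqref{t_regular}] By \eqref{t_main} it suffices to bound $|A|$, and we may assume that $0<\kappa<n$. Let $f\colon Y\to Z$ be the Iitaka fibration of a good minimal model of $X$. Choose $W$ and $H$ as in \eqref{l_base}, and let $C\subset W$ be cut out by $\kappa-1$ general members of $|H|$. Then $M_W\cdot C$ is bounded in terms of $n$ and $v$.

Over a dense open subset $Z^\circ$ of $Z$, the groups $\Aut^0(Y_z)$ form an abelian scheme, isogenous to the family of Albanese varieties. By \eqref{l_height}, its height over $C$ is bounded in terms of $n$ and $v$. Let $\Lambda=H_1(\Aut^0(Y_z))$. By the Lefschetz theorem, the monodromy group $\Gamma$ is the same over $C$ as over $Z^\circ$.

As $q(X)=0$, the global invariant cycle theorem shows that $H^1(Y_z,\QQ)$ has no non-zero invariants. This representation is self-dual and isomorphic to $\Lambda^*\otimes\QQ$, so $(\Lambda^*)_\Gamma$ is finite. The elements of $A$ are torsion sections of the abelian scheme. Hence
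$$
A\subset(\Lambda\otimes\QQ/\ZZ)^\Gamma=\operatorname{Hom}((\Lambda^*)_\Gamma,\QQ/\ZZ),
$$
and we conclude by \eqref{p_monodromy}.
\end{proof}

\begin{proof}[Proof of \eqref{c_all}] Let $G\subset\Bir(X)$ be finite. It acts birationally on $Y$, which is not uniruled by \cite{GHS03}. The kernel $K$ acts faithfully on a rationally connected variety of dimension at most $n$. By \cite{PS16} and \cite{Birkar21}, $K$ has an abelian subgroup of bounded index. By the Chermak--Delgado theorem, \cite[1.41]{Isaacs08}, it has a characteristic abelian subgroup $K_0$ of bounded index.

Let $A\subset G/K$ be given by \eqref{t_main}, and let $G_1\subset G/K_0$ be its inverse image. Then $G_1$ has a bounded number of generators, and its commutator subgroup is contained in $K/K_0$. So the centraliser of each generator has bounded index in $G_1$, and hence so does the centre. The inverse image in $G$ of the centre of $G_1$ is the required subgroup.
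\end{proof}

\end{document}
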